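# Sharpness of Yudovich's uniqueness criterion for the forced two-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yudovich proved that planar Euler flows with $\|\omega\|_{L^p}\lesssim\Theta(p)$ are unique if $\int^\infty dp/(p\Theta(p))=\infty$. We prove the converse. Whenever the integral converges, some initial vorticity in this class has two solutions with the same force. The curl of the force is arbitrarily small in $L^1_tL^\infty_x$.

## 1. Introduction

Consider on $\mathbb R^2$
$$\partial_t\omega+u\cdot\nabla\omega=f,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad \omega(0)=\omega_0. \tag{1}$$
A *solution* is a distributional solution on $[0,1]$ with $u\in C([0,1];L^2\cap L^\infty)$. Both $\omega$ and $f$ have zero spatial mean and are supported in a fixed ball. For a nondecreasing $\Theta:[1,\infty)\to[1,\infty)$, let $Y^\Theta$ be the space with norm $\sup_{p\ge1}\|\omega\|_p/\Theta(p)$.

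**Previous results.** Yudovich [13, 14] proved uniqueness in $L^\infty_tY^\Theta$ when
$$\int_1^\infty\frac{dp}{p\,\Theta(p)}=\infty, \tag{2}$$
for example when $\Theta(p)\sim\log p$. The force cancels in his energy estimate.

Vishik [12] (see also [2]) proved nonuniqueness in $L^\infty_t(L^1\cap L^p)$ for each fixed $2<p<\infty$, with $f\in L^1_t(L^1\cap L^p)$. In 2026, Choi [3], Coiculescu [4], and Hou, Qin, Song and Zhang [8, 9] obtained nonuniqueness with $f=0$. The best growth rate known to me is that of [9]: nonuniqueness holds whenever $\int^\infty dp/\Theta(p)<\infty$, for example when $\Theta(p)\sim p\log^{1+\varepsilon}p$.

That paper also shows that its class of vortex arrays cannot do better, and it states the sharpness of (2) as unresolved. To my knowledge, the whole range from $\log^{1+\varepsilon}p$ to $p\log p$ was open, with or without a force. For the linear continuity equation, the Osgood condition is known to be sharp [5].

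**Theorem.** *Suppose $\int_1^\infty dp/(p\Theta(p))<\infty$, and let $\eta>0$. There are a compactly supported $\omega_0\in Y^\Theta$, locally Lipschitz away from the origin, and a force with*
$$\int_0^1\|f(t)\|_{L^\infty}\,dt\le\eta,$$
*such that (1) has two distinct solutions in $L^\infty(0,1;Y^\Theta)$.*

Thus, for forces in $L^1_tL^\infty_x$, condition (2) is necessary and sufficient for uniqueness in $Y^\Theta$. In particular, uniqueness holds for $\Theta\sim\log p$ and fails for $\Theta\sim\log^{1+\varepsilon}p$. Such a force preserves boundedness of the vorticity, so all the unboundedness comes from $\omega_0$. The proof does use the force, and sharpness for $f=0$ remains open.

**Method.** Disjoint cells accumulate at the origin. Cell $n$ has size $e^{-N_n}$, where $N_n$ grows geometrically, and vorticity of size $A_n\lesssim\Theta(N_n)$. It amplifies the difference of two solutions at a rate comparable to $A_nN_n$, rather than $A_n$. It needs time $O(1/A_n)$, and these times can be made summable exactly when (2) fails.

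One step resembles the approximate cancellation principle of Dafni and Lau [7]. A defect of size $1/\log(1/r)$ is harmless, because a singular kernel sums it over only $\log(1/r)$ scales. Hence a coefficient of logarithmically small oscillation almost commutes with a singular integral; see term $II$ in the proof of their Theorem 5.1.

Lemma 1 is a similar, pointwise estimate for the Bahouri–Chemin vorticity [1], in the style of [10, 15]. It gives a bounded, almost unforced vorticity whose strain has size $N$ and oscillates in time. A weak plane wave in this strain (compare [6]) is violently unstable, as we show using the Meshalkin–Sinai mode equations [11]. As in [3, 8, 9], we finally let the initial perturbation tend to zero while the number of cells tends to infinity.

## 2. Conventions

Write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{a,b\}=\nabla^\perp a\cdot\nabla b$. For a divergence-free $u$ with vorticity $\omega$, put $\mathcal R(u)=\partial_t\omega+u\cdot\nabla\omega$. Integration by parts gives
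$$\int\omega\,u\cdot\nabla g=\mathcal T(u\otimes u,g),\qquad \mathcal T(T,g):=-\int\big[T_{12}(\partial_1^2-\partial_2^2)g+(T_{22}-T_{11})\partial_1\partial_2g\big]. \tag{3}$$

Fix a smooth radial cutoff $0\le\chi\le1$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. Fix $0\le\zeta\in C_c^\infty(0,1)$ with $\int\zeta=1$. Set
$$Z(s)=\int_{-\infty}^s\zeta,\qquad \zeta_j(s)=\zeta(s-j),\qquad Z_j(s)=Z(s-j).$$

Let $\Gamma$ be a large absolute integer. Put $\lambda=11\Gamma$ and $L=94\lambda\Gamma$, and fix $S\in2\pi\mathbb N$ with $S\ge1+L(70L+2)$. The parameter $N$ is taken large after these choices. Constants $C,c$ may depend on $\Gamma$ and $\Theta$.

We write $X\preceq Y$ if $X\le e^{bN}Y$ for large $N$, where **$b$ is absolute and independent of $\Gamma$**. Only finitely many such exponents $b$ occur, and $\Gamma$ is chosen much larger than all of them.

## 3. Bounded vorticity with a large oscillating strain

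Introduce the logarithmic coordinates
$$s=-\frac{\log|x_1x_2|}{2N},\qquad d=\frac{\log|x_1/x_2|}{2N},\qquad r=s-|d|=-\frac{\log\max_i|x_i|}{N}.$$

**Lemma 1.** *Let $H(s,d)$ be supported in $\{s\le6,\ r\ge1\}$, with $|H|\le C$ and Lipschitz constant at most $\Lambda$, where $\Lambda\ge1$. Set*
$$\Omega=\tfrac\pi2\operatorname{sgn}(x_1x_2)H,\qquad V=\nabla^\perp\Delta^{-1}\Omega,\qquad \Sigma(r)=\int_{-\infty}^rH(s,0)\,ds.$$
*Then $V_1=x_1(N\Sigma(r)+O(\Lambda))$ and $V_2=-x_2(N\Sigma(r)+O(\Lambda))$.*

*Proof.* On $\operatorname{supp}\Omega$ we have $e^{-11N}\le|x_i|\le e^{-N}$ and $|x|\ge e^{-6N}$. By symmetry, assume $0<x_1\le x_2=:h$. Split $\Omega$ into
$$\Omega^{\rm near}(z)=\Omega(z)\chi(z/8h),\qquad \Omega^{\rm far}=\Omega-\Omega^{\rm near}.$$
Both parts are odd in each variable, so the $i$th component of either velocity vanishes on $\{x_i=0\}$.

We have $|V_2^{\rm near}|\le Ch$. Also $\partial_1V_1^{\rm near}=-\partial_1\Delta^{-1}\partial_2\Omega^{\rm near}$. For $x'$ on the segment from $(0,h)$ to $x$, this gives
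$$|\partial_1V_1^{\rm near}(x')|\le C\int_{\substack{|z|\le8h\\ e^{-11N}\le|z_2|\le1}}\Big(\frac1h+\frac{\Lambda}{N|z_2|}\Big)\frac{dz}{|x'-z|}\le C\Lambda.$$
Indeed, where $|z_2|<h/2$ we have $|x'-z|\ge h/2$, and the factor $1/N$ cancels $\int dz_2/|z_2|\le CN$. The remaining part is bounded by $C\Lambda h^{-1}\int_{|z|\le 8h}|x'-z|^{-1}dz\le C\Lambda$.

On $B_{2h}$ we have $\nabla V^{\rm far}=\nabla V^{\rm far}(0)+O(1)$, and
$$\partial_1V_1^{\rm far}(0)=-\partial_2V_2^{\rm far}(0)=\frac1\pi\int\frac{z_1z_2}{|z|^4}\,\Omega^{\rm far}(z)\,dz.$$
At $z=e^{-Nr'}(\cos\vartheta,\sin\vartheta)$, the value of $H$ differs from $H(r',0)$ by at most $C\Lambda N^{-1}(1+|\log|\sin2\vartheta||)$. Only $0\le r'\le6$ contributes, so these defects sum to $O(\Lambda)$. Since $\int_0^{2\pi}|\cos\vartheta\sin\vartheta|\,d\vartheta=2$, the displayed expression equals $N\Sigma(r)+O(\Lambda)$. Integrating from the axes finishes the proof. ∎

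**Proposition 2.** *There are divergence-free fields $V(t,x)$ and $V^\flat(t,x)$, independent of $t$ for $t\le0$ and for $t\ge S$, with the following properties. Their vorticities are Lipschitz, with gradients $\preceq1$.*

*(a) $V$ is supported in $B_1$, and*
$$|V|\le Ce^{-N},\qquad |\operatorname{curl}V|\le C,\qquad |\mathcal R(V)|\le CN^{-1/5}.$$

*(b) In $B_{1/2}$, $\operatorname{curl}V$ vanishes where $|x_1x_2|<e^{-12N}$, and $|V\cdot\nabla(x_1x_2)|\le CN^{2/5}|x_1x_2|$.*

*(c) $V^\flat$ is supported in $\{|x|\le e^{-20N}\}$. In the core $\{|x|\le e^{-21N}\}$ it is irrotational, and*
$$V+V^\flat=\alpha(t)(x_1,-x_2),\qquad \alpha(t)=-N\cos t+o(N)\ \text{ uniformly on }[0,S].$$
*For Lipschitz $0\le\gamma(t)\le1$, we have $|\mathcal R(V+\gamma V^\flat)-\mathcal R(V)|\le e^{-N}(1+|\gamma'|)$.*

*Proof.* Let $\epsilon=N^{-1/5}$. On $[0,S]$ put $\sigma_0=1-\cos t$ and $\sigma_1=|\sin(t/2)|$, and extend both by zero. Set
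$$\sigma=\sigma_0+\epsilon\sigma_1,\qquad X(t)=\int_0^t\sigma.$$
Define $G$ by $G(X(t))=\sigma_0(t)$, with $G=0$ outside $[0,X(S)]$. Since $|\sigma_0'|\le2\sigma/\epsilon$, the function $G$ is $2/\epsilon$-Lipschitz. Define
$$Y(s,d)=\operatorname{sgn}(d)\int_r^s\frac{dr'}{\epsilon+Z_4(r')},$$
$$H=\zeta_4(s)\,G(X(t)-Y)+Z_1(r)\big[\epsilon\sigma\zeta_2(s)+\epsilon\sigma_1\zeta_4(s)-\zeta_5(s)\big].$$
Since $|\nabla Y|\le C/\epsilon$, Lemma 1 applies with $\Lambda=C\epsilon^{-2}=CN^{2/5}$. Also $|\partial_tH|\le C\Lambda$. Evaluating at $d=0$ gives
$$\Sigma(t,r)=\sigma(t)\big(\epsilon Z_2(r)+Z_4(r)\big)-Z_5(r).$$

On the support of the first term of $H$, we have $4\le s\le5$ and $|Y|\le3S<1/\epsilon$. Hence $3<r\le5$ there, and $\Sigma\,\partial_dY=\sigma$. So $\partial_t+\Sigma\partial_d$ annihilates that term. The second term has time derivative $O(\epsilon)$, and it depends on $d$ only where $r\le2$, where $\Sigma=0$. Thus
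$$\partial_tH+\Sigma\,\partial_dH=O(\epsilon).$$

Let $\Psi=\Delta^{-1}\Omega$. By Lemma 1, the field $\nabla^\perp\Psi$ moves $(s,d)$ with velocity $(0,\Sigma)+O(\Lambda/N)$. Its residual is therefore $O(\epsilon+\Lambda^2/N)=O(N^{-1/5})$.

Take $V=\nabla^\perp(\chi\Psi)$. On $B_1\setminus B_{1/2}$, the functions $\Psi$, $\partial_t\Psi$ and their spatial derivatives are $O(Ne^{-2N})$. Together with Lemma 1 and the support of $\Omega$, this proves (a) and (b).

Put $\alpha(t)=\partial_1V_1(t,0)$. Lemma 1 gives $\alpha=N((1+\epsilon)\sigma-1)+O(\Lambda)$, which has the stated asymptotics. Near the origin, $P=\Psi+\alpha x_1x_2$ is harmonic and, by oddness, vanishes to fourth order. Estimating the fourth derivatives of the Newtonian potential gives
$$|\nabla^jP|+|\nabla^j\partial_tP|\le CNe^{12N}|x|^{4-j}\qquad(0\le j\le4,\ |x|\le e^{-20N}).$$
Set $V^\flat=-\nabla^\perp(\chi(e^{20N}x)P)$. On its support, $\Omega=0$ and $|V|\le CN|x|$. Assertion (c) follows. ∎

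## 4. An instability in the core

For $0\le t\le S$, put $\kappa(t)=\exp(2\int_0^t\alpha)$. Then
$$\log\kappa=-2N\sin t+o(N),\qquad |(\log\kappa)'|\le3N.$$
Let $\mu=e^{-31N}$ and $R=e^{4N}$. Introduce moving coordinates by
$$x=\mu(\kappa^{1/2}y_1,\kappa^{-1/2}y_2),\qquad \Delta_t=\kappa^{-1}\partial_1^2+\kappa\,\partial_2^2.$$
The disc $|y|\le R^2$ always lies in $\{|x|\le\frac12e^{-21N}\}$.

Suppose that in this disc $u$ is $\alpha(x_1,-x_2)$ plus a field with stream function $\mu^2\psi(t,y)$. Then
$$\mathcal R(u)=\partial_t(\Delta_t\psi)+\{\psi,\Delta_t\psi\}. \tag{4}$$
Let $\tilde u$ solve (1) with force $\mathcal R(u)$, and let $\tilde u-u$ have stream function $\mu^2\varphi$. With $w=\nabla_y^\perp\varphi$, the vorticity difference $\theta=\Delta_t\varphi$ satisfies
$$\partial_t\theta+(\nabla^\perp\psi+w)\cdot\nabla\theta=-w\cdot\nabla\Delta_t\psi. \tag{5}$$
For a test function $g$ supported in the disc, it follows that
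$$\frac d{dt}\int\theta g=\int\varphi\,\mathcal L_\psi g+\int\theta\,w\cdot\nabla g,\qquad \mathcal L_\psi g:=\Delta_t(\partial_tg+\{\psi,g\})-\{\Delta_t\psi,g\}. \tag{6}$$

We construct solutions of $\mathcal L_\psi g=0$ that decay rapidly in time. They are localized in space, so we need no detailed information about $\tilde u$ outside the core.

**Lemma 3.** *Let $[t_0,t_1]\subset[0,S]$ with $t_1=t_0+70L$. There is a smooth $a(t)$, supported in $(t_0,t_1)$, with*
$$0\le a\le C/N,\qquad \int(|a'|+Na)\,dt\le C/N,\qquad \kappa\ge c\ \text{ on }\operatorname{supp}a,$$
*and with the following property. Fix $y_*\in\mathbb R^2$ and $k\in\{1,2\}$, and write $z=y-y_*$. For each phase $\vartheta$ there is a complex solution $g^\vartheta$ of*
$$\mathcal L_\psi g=0,\qquad \psi=-a\kappa^{-1}\cos(y_2-\vartheta),$$
*on $[t_0,t_1]\times\mathbb R^2$, such that:*

*(i) $|\nabla^lg^\vartheta|+|\nabla^l\partial_tg^\vartheta|\le C_{l,m}\,e^{10N}(1+e^{-3N}|z|)^{-m}$ for all $l,m$;*

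*(ii) $\|g^\vartheta(t_1)\|_\infty\preceq e^{-5LN/2}$;*

*(iii) the average of $g^\vartheta(t_0)$ over $\vartheta$ is $\bar g=z_k^3E(z)$, where $E(0)=1$ and $|\nabla^lE|\le C_l$.*

*Proof.* Divide $[t_0,t_1]$ into $10L$ intervals of length $7$. In the odd-numbered ones, choose a subinterval of length $1/N$ on which $\kappa\asymp e^N$. In the even-numbered ones, choose one on which $\kappa\asymp1$. On each chosen subinterval $[t',t'+1/N]$, put $a=N^{-1}\zeta(N(t-t'))$. Each of these pulses has integral $\varepsilon:=N^{-2}$.

For the given $\psi$, the equation reads
$$\partial_tg=a(\kappa^{-1}+\Delta_t^{-1})\big(\sin(y_2-\vartheta)\,\partial_1g\big).$$
The function $e^{i\xi\cdot z}\sum_jc_j(t,\xi)e^{ij(y_2-\vartheta)}$ solves it if
$$\dot c_j=\frac a2\beta_j(c_{j-1}-c_{j+1}),\qquad \beta_j=\frac{\xi_1}{\kappa}\Big(1-\frac1{(\xi_1/\kappa)^2+(j+\xi_2)^2}\Big). \tag{7}$$
We take complex $\xi$ in the polydisc $|\xi_1-1|,|\xi_2|<e^{-2N}$. Use the norm $\|\mathbf c\|=\sum2^{|j|}|c_j|$, and let $\mathbf c'$ be $\mathbf c$ with its zeroth entry removed.

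Solve (7) *backward* through one pair of pulses, starting with $c_0=1$ and $\|\mathbf c'\|\le\varepsilon^2$.

The first pulse met has $\kappa\asymp1$. There $|\beta_j|\le C$ and $\operatorname{Re}\beta_{\pm1}\ge c$. Thus $\mathbf c$ changes by $O(\varepsilon)$, and
$$\frac d{dt}(c_1-c_{-1})=\frac a2\big(\beta_1+\beta_{-1}+O(\varepsilon)\big).$$
After this pulse, $|c_0|\le2$, $\|\mathbf c'\|\le C\varepsilon$ and $|c_1-c_{-1}|\asymp\varepsilon$.

The second pulse has $\kappa\asymp e^N$. There $\beta_0=-\kappa(1+o(1))$, and $|\beta_j|\le Ce^{-N}$ for $j\ne0$. Let $m'$ be the supremum of $\|\mathbf c'\|$ during this pulse. Then $|c_0|\le2+C\varepsilon e^Nm'$, so $\mathbf c'$ changes by at most $C\varepsilon e^{-N}+C\varepsilon^2m'$. Hence $m'\le C\varepsilon$, and $\mathbf c'$ changes by $O(\varepsilon^3)$. The equation for $c_0$ now gives $|c_0|\asymp\varepsilon^2e^N$ after the pulse.

So each pair preserves the condition $\|\mathbf c'\|\le\varepsilon^2|c_0|$ and multiplies $|c_0|$ by at least $e^{N/2}$. During the pair, $\|\mathbf c\|$ is at most $C$ times the resulting $|c_0|$.

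Start at $t_1$ with $c_0=1$ and $\mathbf c'=0$, and divide the solution by $c_0(t_0,\xi)$. The result is holomorphic in $\xi$ and satisfies
$$c_0(t_0,\xi)=1,\qquad \|\mathbf c(t,\xi)\|\le C,\qquad \|\mathbf c(t_1,\xi)\|\le e^{-5LN/2}.$$

Choose a Schwartz function $E_0$ with $E_0(0)=1$ and Fourier support in $B_1$. Put $E(z)=e^{iz_1}E_0(e^{-3N}z)$ and write $z_k^3E(z)=\int\nu(\xi)e^{i\xi\cdot z}d\xi$. Then $\nu(\xi)=e^{15N}\nu_0(e^{3N}(\xi-(1,0)))$ for a fixed smooth $\nu_0$ supported in $B_1$. Define
$$g^\vartheta=\int\nu(\xi)\,e^{i\xi\cdot z}\sum_jc_j(t,\xi)e^{ij(y_2-\vartheta)}\,d\xi.$$
Properties (ii) and (iii) are immediate. Cauchy's estimates and integration by parts in $\xi$ give (i). ∎

## 5. The cascade

Set
$$N_n=\lambda^n,\qquad \ell_n=e^{-N_n},\qquad \delta_n=e^{-\Gamma N_n},\qquad q_n=(3\ell_n,0),$$
$$A_n=\min\Big\{N_n^{1/20},\ \inf_{1\le p\le N_n}\frac{N_n\Theta(p)}p\Big\}.$$
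The hypothesis gives $\sum_j1/\Theta(\lambda^j)<\infty$. Moreover,
$$\frac1{A_n}\le N_n^{-1/20}+\sum_{0\le j<n}\frac{\lambda^{j+1-n}}{\Theta(\lambda^j)}.$$
Hence $\sum1/A_n<\infty$. Choose $n_0$ large, in particular so that $\sum_{n\ge n_0}S/A_n\le1$. Since $A_n\le\Theta(p)\max(1,N_n/p)$ for every $p\ge1$, we also have
$$\Big(\sum_{n\ge n_0}A_n^p\ell_n^2\Big)^{1/p}\le\sup_nA_ne^{-N_n/p}\le\Theta(p). \tag{8}$$

*Cell $n$* is the disc $B(q_n,\ell_n)$. The cells are disjoint. Given a starting time $T_n$, *cell units* use the position $(x-q_n)/\ell_n$ and the time $A_n(t-T_n)$. Velocity, vorticity and force are divided by $A_n\ell_n$, $A_n$ and $A_n^2$ respectively.

Fix $M\ge n_0$. We construct a field $u$ with Lipschitz vorticity and put $f=\mathcal R(u)$. In each cell $n_0\le n\le M$, place the field $V$ of Proposition 2, in cell units and with $N=N_n$. The field $u$ is the sum of these fields and of small controls specified in Section 6.

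Fix a smooth divergence-free $v_*$ supported in $\{1<|x|<2\}$, with $\|v_*\|_\infty=1$. Let $\tilde u$ be the unique bounded-vorticity solution [13] with force $f$ and
$$\tilde u(0)=u(0)+\delta_{M+1}v_*.$$
Write $v=\tilde u-u$ and $\theta=\operatorname{curl}v$, so that
$$\partial_t\theta+\tilde u\cdot\nabla\theta=-v\cdot\nabla\omega. \tag{9}$$

Let $T_n$ be the first time at which $\|v\|_\infty=\delta_{n+1}$. Thus $T_M=0$. Since $V$ is stationary at negative times, $T_n$ need not be known in advance. The construction consists of finitely many choices, each of which changes $u$ only at later times.

*Stage $n$* begins at $T_n$. Its controls lie in cell $n$, except for one *seed pulse*. That pulse ends before $T_{n-1}$, has velocity $O(\delta_{n+1})$, and is supported in a disc of radius $\delta_{n+1}^3$ that meets $\operatorname{supp}\theta(T_n)$.

Write $f=\sum f_n$, where $f_n$ consists of the residual of the field of cell $n$ and all terms involving its seed pulse.

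**Proposition 4.** *The controls can be chosen so that, for $n_0\le n\le M$,*
$$T_{n-1}\le T_n+S/A_n,\qquad \int_0^1\|f_n\|_\infty\,dt\le CN_n^{-1/10},\qquad \|f_n\|_{L^\infty_{t,x}}\le C_n.$$
*The constants are independent of $M$.*

We prove this by downward induction on $n$, which in particular gives $T_n\le1$.

For large $n_0$, the force bounds keep $\int\|f\|_\infty dt\le1$, and the support of $f(t)$ has bounded measure. Transport and (8) therefore give
$$\|\omega(t)\|_p+\|\tilde\omega(t)\|_p\le C\Theta(p). \tag{10}$$
The velocities are then uniformly bounded, so all vorticities and forces are supported in a fixed ball. The Biot–Savart law and the momentum equation give
$$\|u\|_{L^2\cap C^{1/2}}+\|\tilde u\|_{L^2\cap C^{1/2}}+\|\partial_tv\|_2\le C. \tag{11}$$

From now on fix $n$, and write $N=N_n$.

**Lemma 5.** *In cell units, $\theta$ vanishes on $\{|x|\le e^{-16N}\}$ at the start of stage $n$.*

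*Proof.* Consider the $1$-Lipschitz function
$$\Xi(x)=\min\big\{|x_1x_2|+e^{-30N}|x|,\ \tfrac12e^{-30N}\big\}.$$
It takes its maximum value on the initial support of $\theta$. Before stage $n$ it also does so on the support of $\omega$, except possibly on earlier seed pulses.

Before stage $n$, both $v$ and the seed pulses have velocity at most $e^{-31N}$ in cell units. By Proposition 2(a,b), along any trajectory of $\tilde u$,
$$|\dot\Xi|\le CN^{2/5}\,\Xi+Ce^{-31N}.$$
By (9), $\theta$ is transported by $\tilde u$ and is created only on $\operatorname{supp}\omega$. The seed pulse of stage $m>n$ reduces a lower bound for $\Xi$ on $\operatorname{supp}\theta$ by at most $2\delta_{m+1}^3/\ell_n$. These losses sum to at most $e^{-31N}$.

The elapsed cell time is at most $A_n\le N^{1/20}$. Gronwall's inequality therefore gives
$$\Xi\ge\tfrac12e^{-30N-CN^{9/20}}-CNe^{-31N}>e^{-31N}\quad\text{on }\operatorname{supp}\theta.$$
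But $\Xi<e^{-31N}$ on $\{|x|\le e^{-16N}\}$. ∎

## 6. Proof of Proposition 4

### Step 1. Bringing the difference to the centre of the cell

In this step we use the original units and identify $\mathbb R^2$ with $\mathbb C$. Put $\delta=\delta_{n+1}$ and $\tau=\delta^{50}$.

During $[T_n,T_n+\tau]$, switch on $V^\flat$ with the factor $Z((t-T_n)/\tau)$, and leave it on. By (11) and interpolation, $\|v\|_\infty\le\delta+C\tau^{1/3}<\delta_n$ on this interval. We arrange that
$$|v(T_n+\tau,q_n)|\ge\delta^{94}=e^{-LN}. \tag{12}$$

Let $v^\sharp$ be the mollification of $v(T_n)$ at scale $\delta^3$. By (11), $\|v^\sharp\|_\infty\ge\delta/2$. The Cauchy–Pompeiu formula, with a cutoff at any radius $\varrho$, gives
$$\|v^\sharp\|_\infty\le C\varrho\|\bar\partial v^\sharp\|_\infty+C\varrho^{-1}\|v^\sharp\|_2.$$
Hence $\|\bar\partial v^\sharp\|_\infty\ge c\delta^2$.

The function $\bar\partial v^\sharp$ tends to zero at infinity and is harmonic outside the closed $\delta^3$-neighbourhood of $\operatorname{supp}\theta(T_n)$. Its maximum modulus is therefore attained in that neighbourhood. If $h$ is the mollifier centred at such a maximum point, then
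$$\Big|\int v(T_n)\,\bar\partial h\Big|\ge c\delta^2.$$

Replace $h$ by $h(x)(1-\chi(x/\delta^{10}))$. This changes the integral by $O(\delta^5)$. Now $\|h\|_{C^3}\le C\delta^{-36}$, and $h$ vanishes near all cells $m\ge n+2$, because $\ell_{n+2}=\delta^{11}$. By Lemma 5, $h$ also vanishes on the core of cell $n$.

Let $K$ be smooth and equal to $(z-q_n)^{-1}$ outside $B(q_n,\delta)$, with $\|\nabla^2K\|_2\le C\delta^{-2}$. Let $\psi_*$ be real and supported in $\operatorname{supp}h$, and put $U=\nabla^\perp\psi_*=2i\bar\partial\psi_*$. Formula (3) gives
$$\mathcal T(U\otimes v+v\otimes U,K)=2i\int K''Uv=-8\int v\,\bar\partial\big((z-q_n)^{-3}\psi_*\big).$$
Choose $\psi_*$ to be the real or the imaginary part of $\delta^{40}(z-q_n)^3h$, so that the value $B_*$ of this expression at time $T_n$ satisfies $|B_*|\ge c\delta^{42}$. Note that $\|\psi_*\|_{C^3}\le\delta$.

Compare two options: add the seed pulse $\zeta((t-T_n)/\tau)U$ to $u$, or omit it. In either case, $J=\int\theta K$ satisfies
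$$J'=\mathcal T(u\otimes v+v\otimes u+v\otimes v,K),$$
and $\|v(t)-v(T_n)\|_2\le C\tau$. The two values of $J(T_n+\tau)$ therefore differ by $\tau B_*+O(\tau^2\delta^{-2})$. Choose an option for which $|J(T_n+\tau)|\ge c\delta^{92}$.

During this interval $\omega$ vanishes in the core, and particles move by at most $C\tau$. So $\theta$ still vanishes on the concentric disc of half the core radius. This disc contains $B(q_n,\delta)$. By the Biot–Savart law, $|J|=2\pi|v(q_n)|$, which proves (12).

### Step 2. Levels

We now use cell time and the moving coordinates of Section 4. Let $t_s\le1$ be the end of Step 1. At that time, $\theta=0$ on $|y|\le R^2$ and $|w(t_s,0)|\ge e^{-LN}$. For $0\le j\le L$, put
$$Q_j=\{|y|\le jR\},\qquad D_j=e^{(j-L)N},\qquad \tau_j=e^{\Gamma N/2}D_j.$$
Say that *level $j$ has been reached* once $\max_{Q_j}|w|\ge D_j$ at some time $t\ge t_s$. Level $0$ is reached at $t_s$.

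Before $T_{n-1}$ we have $|w|\preceq e^{-\Gamma N}$. Thus $|w|\le\frac12$, level $L$ cannot be reached, and every level reached has $\tau_j\le1$.

Whenever the highest level reached takes a new value $j$, at a time $t_*$, we begin a new *attempt*. Choose $y_*\in Q_j$ and $k\in\{1,2\}$ with $|w_k(t_*,y_*)|\ge D_j/2$. Write $z=y-y_*$, $t_0=t_*+2\tau_j$ and $t_1=t_0+70L$. The attempt changes $\psi$ as follows.

1. During $[t_*,t_*+\tau_j]$, switch off the pump of the preceding attempt (item 3) with the factor $1-Z((t-t_*)/\tau_j)$. Since $\tau_{j-1}=e^{-N}\tau_j$, all earlier contributions to $\psi$ have ended by $t_*+\tau_j$.

2. During $[t_*+\tau_j,t_0]$, either do nothing or apply the *probe*
$$\zeta\Big(\frac{t-t_*-\tau_j}{\tau_j}\Big)\psi_0,\qquad \psi_0=\rho^4\chi(z/\rho).$$
Here $\rho=e^{-b_0N}$, with an absolute $b_0\ge5$ fixed below.

3. During $[t_0,t_1]$, apply the *pump*
$$-a\kappa^{-1}\cos(y_2-\vartheta)\,\chi(y/R^2),$$
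with $a$ from Lemma 3.

Step 3 chooses $\vartheta$ and decides whether to use the probe. From $T_{n-1}$ onward no new attempt begins, a probe not yet begun is omitted, and everything else runs as scheduled.

There are at most $L$ attempts. By Lemma 3 and (4),
$$|\nabla\psi|+|\nabla\Delta_t\psi|\le C/N,\qquad \int\big\|\partial_t(\Delta_t\psi)+\{\psi,\Delta_t\psi\}\big\|_\infty\,dt\le C/N. \tag{13}$$

**Claim.** *The choices can be made so that, by time $t_1$, either a higher level is reached or $T_{n-1}$ occurs.*

Each attempt lasts at most $70L+2$, so all attempts fit in $[0,S]$. Since level $L$ cannot be reached before $T_{n-1}$, the claim implies $T_{n-1}\le T_n+S/A_n$.

### Step 3. Proof of the claim

Until one of the two alternatives occurs, $|w|\le D_{j+1}$ on $Q_{j+1}$ at all times since $t_s$. The transporting field in (5) has speed at most $1$, and $S<R/2$. Backward trajectories from $|z|\le R/2$ therefore remain in $Q_{j+1}$ down to time $t_s$, when $\theta=0$. By (5) and (13),
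$$|w|+|\theta|\preceq D_j\quad\text{on }|z|\le R/2. \tag{14}$$
Interior elliptic estimates for $\Delta_t\varphi=\theta$, after a linear change of variables of distortion $\preceq1$, give
$$|w(t,y)-w(t,y_*)|\preceq D_j|z|^{1/2}\quad\text{for }|z|\le1. \tag{15}$$

*Choice of the phase.* The contribution of $\psi_0$ to (6) is
$$\mathcal B(t,g)=\int\big(\theta\{\psi_0,g\}+\Delta_t\psi_0\;w\cdot\nabla g\big)\,dy.$$
By polarizing (3), this is the integral of a trilinear expression in $\nabla\psi_0$, $w$ and $\nabla^2g$. Its coefficients are constant multiples of $\kappa^{\pm1}$.

Take $g=\bar g$ from Lemma 3, so that $|\nabla^2\bar g|\le C\rho$ on $\operatorname{supp}\psi_0$. By (15), replacing $w$ by the constant $w_*=w(t_*,y_*)$ changes $\mathcal B(t_*,\bar g)$ by $\preceq\rho^{13/2}D_j$. For that constant, the value is
$$\int\psi_0\;w_*\cdot\nabla\Delta_t\bar g=6\kappa^{\pm1}(w_*)_k\,\rho^6\!\int\chi+\mathrm{error},\qquad |\mathrm{error}|\preceq\rho^7D_j.$$
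The implicit exponents here do not depend on $b_0$. Fix $b_0$ large enough that the main term dominates. Then $D_j\preceq|\mathcal B(t_*,\bar g)|$.

Since $\bar g$ is the average of the functions $g^\vartheta(t_0)$, we can choose $\vartheta$ so that
$$B:=|\mathcal B(t_*,g^\vartheta(t_0))|\quad\text{satisfies}\quad D_j\preceq B. \tag{16}$$
Set $g=\chi(2z/R)g^\vartheta$, extended as constant in time for $t\le t_0$, and put $I(t)=\int\theta g\,dy$. We apply the probe exactly when
$$|I(t_*+\tau_j)|<\tau_jB/3.$$
Suppose now that neither alternative in the claim occurs by $t_1$.

*The signal persists during the probe.* For $t_*\le t\le t_0$, we can write $\mathcal B(t,g)=\int v\cdot W\,dx$ in the original units. Here $W$ is compactly supported, and $\|W\|_{H^1}+\|\partial_tW\|_1\preceq1$. With $\mathbb P$ the Leray projection,
$$\partial_tv=-\mathbb P\operatorname{div}(\tilde u\otimes\tilde u-u\otimes u),\qquad \|\tilde u\otimes\tilde u-u\otimes u\|_2\le C\delta_n.$$
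Hence $|\frac d{dt}\mathcal B(t,g)|\preceq e^{-\Gamma N}$. On $[t_*,t_0]$, therefore,
$$|\mathcal B(t,g)-\mathcal B(t_*,g)|\preceq e^{-\Gamma N/2}D_j.$$
By (16) and the choice of $\Gamma$, this is at most $B/4$. So the probe, if applied, contributes at least $3\tau_jB/4$ in modulus to the change in $I$.

*All other contributions are small.* Use (6) on $[t_*+\tau_j,t_1]$, with $\varphi(t,y_*)=0$, so that $|\varphi|\le R$ on $\operatorname{supp}g$.

The cutoff in the pump equals $1$ on $\operatorname{supp}g$. Thus, after $t_0$, the function $\mathcal L_\psi g$ is supported in $R/4\le|z|\le R/2$. By Lemma 3(i), it is $O(e^{-mN})$ for every fixed $m$. Its total contribution is therefore at most $D_0^2$.

By (14), the total contribution of the quadratic term in (6) is
$$\preceq D_j^2=e^{-\Gamma N/2}\tau_jD_j.$$
By (16), these two errors together are at most $\tau_jB/8$.

Whether or not the probe was applied, we conclude that
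$$|I(t_1)|\ge\tau_jB/5\ge D_j^2\ge e^{-2LN}.$$
On the other hand, (14) and Lemma 3(ii) give $|I(t_1)|\preceq e^{-5LN/2}$. For large $\Gamma$ this is a contradiction, which proves the claim.

### Step 4. The force

Return to the original units. By Proposition 2 and (13), the field in cell $n$ contributes at most
$$CA_n^2N^{-1/5}+CA_n/N\le CN^{-1/10}$$
to $\int_0^1\|f_n\|_\infty dt$.

The seed pulse meets only cells $m\le n+1$, and no other seed pulse is active at the same time. In those cells $|\nabla\omega|\le e^{bN_{n+1}}\le\delta_{n+1}^{-1}$, with $b$ absolute. Since $\|\psi_*\|_{C^3}\le\delta_{n+1}$ and the pulse lasts $\delta_{n+1}^{50}$, all terms involving it contribute at most $C\delta_{n+1}$.

Finally, all switching intervals of stage $n$ have lengths bounded below in terms of $n$ alone. Hence $\|f_n\|_{L^\infty_{t,x}}\le C_n$. This proves Proposition 4. ∎

## 7. Proof of the theorem

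Enlarge $n_0$ so that $\sum_{n\ge n_0}CN_n^{-1/10}\le\eta$. For each $M$, Proposition 4 gives solutions $u^M$ and $\tilde u^M$ on $[0,1]$ with a common force $f^M=\sum_nf_n^M$. Since $T_{n_0-1}\le1$,
$$\sup_{0\le t\le1}\|\tilde u^M(t)-u^M(t)\|_\infty\ge\delta_{n_0}. \tag{17}$$

Both initial velocities converge to the same field $u_0$, the sum of the initial states of all cells $n\ge n_0$. Its vorticity $\omega_0$ is compactly supported and locally Lipschitz away from the origin. By (8), $\omega_0\in Y^\Theta$.

Along a diagonal subsequence, each $f_n^M$ converges weak-* in $L^\infty_{t,x}$. The tails of the sums are uniformly small in $L^1_tL^\infty_x$. So $f^M$ converges in distributions to a function $f$, and lower semicontinuity gives $\int_0^1\|f\|_\infty dt\le\eta$.

The same bounds show that the functions $t\mapsto\|f^M(t)\|_\infty$ are uniformly integrable. By the momentum equation, $u^M$ and $\tilde u^M$ are equicontinuous in time with values in $L^2$. They are bounded in $C^{1/2}_x$. They are also uniformly $O(|x|^{-2})$ at infinity, because their vorticities have zero mean and lie in a fixed ball.

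By Arzelà–Ascoli, a further subsequence converges in $C([0,1];L^2\cap L^\infty)$ to limits $u$ and $\tilde u$. Both limits solve (1) with datum $\omega_0$ and force $f$. Their vorticities lie in $L^\infty(0,1;Y^\Theta)$ by (10), and they are distinct by (17). ∎
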